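\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,bm}
\usepackage[text={6.5in,9in},centering]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mat}[1]{\bm{#1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\colnorm}[1]{\left\|#1\right\|_{\rm col}}
\newcommand{\frobnorm}[1]{\left\|#1\right\|_{\rm F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\begin{document}
\title[Error bounds for product-state approximation]{Error bounds for product-state approximation of local Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Product states underlie mean-field theory, and they give one of the main obstructions to quantum PCP constructions. Brand\~ao and Harrow showed that they approximate the ground energy of a two-local Hamiltonian on a graph of degree $D$ within $O(D^{-1/3})$ per term. This leaves open the correct exponent, as well as the case of noncommuting $k$-local terms on a sparse hypergraph.

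This paper settles both problems. It treats a local measurement as an unbiased random quantization of the state, and it bounds the resulting error by a column norm of the interaction strengths. For two-local Hamiltonians with local dimension $d$, the error per term is $O(\sqrt{d\log d/D})$ at every temperature. For $k$-local Hamiltonians in which each site meets $D$ terms and each pair of sites shares at most $\Delta$, the error per term in the ground energy is $O_{k,d}(\sqrt{\Delta/D})$. Both square roots are optimal. As a consequence, $O_{k,d}(\epsilon^{-2})$ random sites determine the free energy density of a dense quantum Hamiltonian to within $\epsilon$, and this rate is optimal too.
\end{abstract}
\maketitle

\section{Introduction}

A state of $n$ quantum particles takes exponentially many numbers to describe, so the energy of a large system is usually beyond direct computation. A product state takes only linearly many. Mean-field theory restricts attention to product states, in the belief that a particle with many neighbors cannot be very entangled with most of them. When the belief is justified, the ground energy has a short classical witness.

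Consider $n$ sites of dimension $d\ge2$ and a \emph{$k$-local Hamiltonian} $H=\sum_e h_e$, where $k\ge2$. Here $e$ ranges over sets of at most $k$ sites, and $h_e$ is a Hermitian operator acting on the sites in $e$. The free energy at temperature $T\ge0$ is
\[
F_T(H)=\min_{\rho}\,\bigl[\tr(H\rho)-T S(\rho)\bigr],
\]
where $\rho$ ranges over states and $S$ is the von Neumann entropy. In particular, $F_0(H)$ is the ground energy. Let $F_T^{\rm prod}(H)$ be the same minimum over product states. How large can
\[
\gap_T(H)=F_T^{\rm prod}(H)-F_T(H)
\]
be?

The basic result is due to Brand\~ao and Harrow \cite{BH16}. For terms of norm at most one on the edges of a $D$-regular graph, they bound the zero-temperature gap per term by $12(d^2\log d/D)^{1/3}$. Bergamaschi \cite{Ber23} extends the estimate to positive temperature and to $k$-local terms. His bound has the same exponent $1/3$, and it is informative only when there are many more than $n^{k-1}$ terms. For sparse hypergraphs, Aharonov and Eldar \cite{AE15} obtain classical witnesses under a local expansion hypothesis, but they require the terms to commute.

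This paper finds the optimal exponent and removes the need for commutativity. The method comes from the analysis of random matrix approximation by Gittens and Tropp \cite{GT09}. They replace a matrix by an unbiased random approximant, group the error by columns, and pay for each column with the square root of its total variance. We do the same with a quantum state, letting a measurement supply the approximant.

\subsection{Summary of results}
As in \cite{GT09}, $\colnorm{\mat{A}}$ is the sum of the $\ell_2$ norms of the columns of $\mat{A}$. We attach two matrices to $H$. The matrix $\mat{K}$ has a row for each site $i$ and a column for each nonempty set $c$ of fewer than $k$ sites. The matrix $\mat{J}$ has a row and a column for each site. Their entries are
\[
K_{ic}=\norm{h_{c\cup\{i\}}}\quad(i\notin c),\qquad\qquad J_{ij}=\sum\nolimits_{e\ni i,j}\norm{h_e}\quad(i\ne j),
\]
and all other entries are zero. The two matrices coincide when $k=2$.

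Our first bound holds at every temperature:
\[
\gap_T(H)\le 2(k-1)\sqrt{(2d+1)\log d}\;\colnorm{\mat{K}}.
\]
On a $D$-regular graph it gives $4\sqrt{(2d+1)\log d/D}$ per term, and an example on qubits shows that the rate $D^{-1/2}$ cannot be improved. When $k=2$ and $T=0$, a separate argument shows that the best constant in front of $\colnorm{\mat{K}}$ is exactly $\frac12\sqrt{d-1}$.

Our second bound involves only pairs of sites, whatever the locality:
\[
\gap_0(H)\le 3(8d+4)^{(k-1)/2}\sqrt{\log d}\;\colnorm{\mat{J}}.
\]
If each site meets $D$ terms and each pair shares at most $\Delta$, the error per term is therefore $O_{k,d}(\sqrt{\Delta/D})$. This rate is optimal for every $k$. We also give a version at positive temperature, with a slower rate that we do not claim is optimal.

Finally, we show that the free energy density of a dense $k$-local Hamiltonian differs from that of a sample of $q$ sites by $O_{k,d}(q^{-1/2})$, uniformly in the temperature.

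\subsection{Outline}
Section \ref{sec:related} discusses earlier work, and Section \ref{sec:background} fixes notation and recalls standard inequalities. Section \ref{sec:quant} describes the quantization scheme and bounds its second moment. Sections \ref{sec:free} and \ref{sec:hyper} prove the two column-norm bounds; each section goes on to establish optimality and to give an application. Section \ref{sec:sampling} proves the sampling bound and compares it with earlier ones.

\section{Related Work}
\label{sec:related}

Our arguments draw on four lines of research.

\subsection{Product-state approximation}
Brand\~ao and Harrow \cite{BH16} measure a few random sites and use the chain rule for mutual information to show that the others are nearly uncorrelated. The terms that touch measured sites are lost. Measuring a fraction $p$ of the sites thus costs about $p+(pD)^{-1/2}$, which explains the exponent $1/3$. We keep their use of the chain rule, but we lose no terms. Free energies are treated by Bravyi, Chowdhury, Gosset, and Wocjan \cite{BCGW22} for dense two-local Hamiltonians. For $m$ bounded $k$-local terms, Bergamaschi \cite{Ber23} bounds the gap by $\tilde O_{k,d}(n^{(k-1)/3}m^{2/3})$. These are the strongest general bounds known to us.

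Aharonov and Eldar \cite{AE15} consider commuting $k$-local Hamiltonians whose small sets of sites expand within a factor $1-\epsilon$ of the maximum. They show that approximating the ground energy per term within $O_{k,d}(\epsilon)$ is in {\sf NP}.

Jeronimo, Wu, and Xu \cite{JWX26} prove de Finetti theorems for symmetric states by rounding to a product vector of maximal overlap. We borrow that device in Proposition \ref{prop:sharp}, and nowhere else.

\subsection{Random quantization}
Let $\mat{X}$ have independent entries and mean $\mat{A}$, and let $\mat{\Sigma}$ hold the standard deviations of the entries. Gittens and Tropp \cite{GT09} prove that
\[
\E\norm{\mat{A}-\mat{X}}_{\infty\to1}\le2\bigl(\colnorm{\mat{\Sigma}}+\colnorm{\mat{\Sigma}^T}\bigr).
\]
They write the norm as a sum over columns, apply symmetrization and Rademacher comparison, and finish with a second-moment estimate in each column. Related tools appear in \cite{RV07}. Sections \ref{sec:free} and \ref{sec:hyper} adapt the columnwise estimate. Measurement outcomes are dependent, so an entropy budget for each column takes the place of independence. Section \ref{sec:sampling} uses the symmetrization and comparison steps as well. Our unbiased approximant is the usual least-squares estimator of state tomography \cite{GKKT20}, also called a classical shadow \cite{HKP20}.

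\subsection{Conditioning and classical mean-field theory}
That conditioning on a few variables removes most correlations was observed by Montanari \cite{Mon08} and by Raghavendra and Tan \cite{RT12}. Jain, Koehler, and Risteski \cite{JKR19} apply this principle to free energies, and Kozma and Samotij \cite{KS23} apply it to hypergraphs with small codegrees. Augeri \cite{Aug21} obtains the square-root rate for classical Ising models by a transportation argument. The leave-one-out entropy curve of Section \ref{sec:hyper} comes from the area theorem of coding theory \cite{MMU08}.

\subsection{Random sampling of sites}
Alon, Fernandez de la Vega, Kannan, and Karpinski \cite{AFKK03} show that $\tilde O(\epsilon^{-4})$ random variables determine the value of a dense constraint satisfaction problem. The optimal order $\epsilon^{-2}$ was obtained recently for Max-Cut by Bender and Krauthgamer \cite{BK26}, and for fixed arity and alphabet by Bei and Wu \cite{BW26}. The classical zero-temperature rate in Theorem \ref{thm:sampling} is theirs. Sampling bounds for classical free energies are due to Jain, Koehler, and Mossel \cite{JKM18}, and bounds for quantum ground energies are due to Bergamaschi \cite{Ber23}.

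\section{Background}
\label{sec:background}

Logarithms are natural, and $[n]=\{1,\dots,n\}$. We write $i$ for the singleton $\{i\}$. For a set $e$ of sites, $e_{<i}$ and $e_{>i}$ are the sets of its elements below and above $i$. The operator, trace, and Frobenius norms are $\norm{\cdot}$, $\norm{\cdot}_1$, and $\frobnorm{\cdot}$. The marginal of a state $\rho$ on $e$ is $\rho_e$. If $Y_1,\dots,Y_n$ are one-site matrices, then $Y_e=\bigotimes_{i\in e}Y_i$. The letter $C$ denotes a constant that depends only on $k$ and $d$ and may change from line to line.

The entropy $S$ is concave, and it lies in $[0,r\log d]$ for a state of $r$ sites. Conditional entropy obeys the chain rule, and it does not decrease when the conditioning system is measured. See \cite{Wat18} for these facts. The relative entropy is $S(\alpha\|\beta)=\tr\alpha(\log\alpha-\log\beta)$.

\begin{prop}\label{prop:pinsker}
For states $\alpha$ and $\beta$,
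\[
\norm{\alpha-\beta}_1^2\le2S(\alpha\|\beta)\qquad\text{and}\qquad\bigl\|\sqrt\alpha-\sqrt\beta\bigr\|_{\rm F}^2\le S(\alpha\|\beta).
\]
\end{prop}

The first bound is Pinsker's inequality. The second follows from the scalar inequality $(\sqrt x-\sqrt y)^2\le x\log(x/y)-x+y$. Sum it over the eigenvalues $x$ of $\alpha$ and $y$ of $\beta$, with the squared overlaps of the eigenvectors as weights.

We also need a vector form of the Rademacher comparison theorem.

\begin{prop}[\cite{Mau16}]\label{prop:maurer}
Let $\mathcal G\subset(\mathbb R^L)^q$ be compact, and let $f:\mathbb R^L\to\mathbb R$ be $1$-Lipschitz for the Euclidean norm. If $\varepsilon_a$ and $\varepsilon_{al}$ are independent Rademacher variables, then
\[
\E\max_{g\in\mathcal G}\sum\nolimits_a\varepsilon_af(g_a)\le\sqrt2\,\E\max_{g\in\mathcal G}\sum\nolimits_{a,l}\varepsilon_{al}\,g_{al}.
\]
\end{prop}

\section{Random Quantization of a State}
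\label{sec:quant}

By Carath\'eodory's theorem, there is a finitely supported probability measure $\nu$ on unit vectors in $\C^d$ under which $(uu^*)^{\otimes3}$ has the same mean as under the uniform measure. Thus, for $r\le3$,
\begin{equation}\label{eq:design}
\sum\nolimits_u\nu(u)\,u_{a_1}\cdots u_{a_r}\bar u_{b_1}\cdots\bar u_{b_r}
=\frac{\#\{\text{permutations }\pi\text{ of }[r]:a_l=b_{\pi(l)}\text{ for all }l\}}{d(d+1)\cdots(d+r-1)}.
\end{equation}
Define
\[
M(u)=d\,\nu(u)\,uu^*\qquad\text{and}\qquad X(u)=(d+1)uu^*-I.
\]
The case $r=1$ of \eqref{eq:design} says that the $M(u)$ form a measurement. The case $r=2$ says that $X$ is unbiased: for every $d\times d$ matrix $Y$,
\begin{equation}\label{eq:unbiased}
\sum\nolimits_u\tr(M(u)Y)\,X(u)=Y.
\end{equation}

Fix a state $\rho$ of $n$ sites and measure \emph{every} site. Let $X_i$ be the value of $X$ at the outcome of site $i$. For disjoint sets $R$ and $B$, let $\rho_B^R$ be the state of $B$ obtained by measuring only $R$ and conditioning on the outcomes. We evaluate $\rho_B^R$ at the outcomes of the full measurement, so all these random states live on one finite probability space. Write $\E_R$ for expectation conditional on the outcomes in $R$.

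If $A$, $B$, and $R$ are disjoint, then \eqref{eq:unbiased}, applied at each site of $A$, gives
\begin{equation}\label{eq:cond}
\E_R\bigl[X_A\otimes\rho_B^{R\cup A}\bigr]=\rho_{A\cup B}^R.
\end{equation}
Taking partial traces, we get $\E_RX_A=\rho_A^R$ and $\E_R\rho_B^{R\cup A}=\rho_B^R$. Put $\eta_B(R)=\E S(\rho_B^R)$. The last identity implies
\begin{equation}\label{eq:drop}
\eta_B(R)-\eta_B(R\cup A)=\E S\bigl(\rho_B^{R\cup A}\,\big\|\,\rho_B^R\bigr)\ge0.
\end{equation}

\subsection{Second moment of the approximant}
The matrix $X(u)$ has trace norm $2d-1$, so a crude second-moment bound costs a factor of order $d^2$ per site. The next result reduces the cost to order $d$.

\begin{prop}\label{prop:moment}
Let $A$ be a set of $r$ sites, and let $h$ be a linear map from $(\C^d)^{\otimes A}\otimes\mathcal B$ to $(\C^d)^{\otimes A}\otimes\mathcal B'$, where $\mathcal B$ and $\mathcal B'$ are finite-dimensional Hilbert spaces. For a tuple $u$ of outcomes on $A$, let $M_A(u)$ and $X_A(u)$ be the corresponding tensor products, and put $G(u)=\tr_A[(X_A(u)\otimes I)h]$. Then
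\[
\Gamma:=\sum\nolimits_uM_A(u)\otimes G(u)^*G(u)\preceq(2d+1)^r\norm{h}^2I.
\]
\end{prop}

\begin{proof}
Suppose first that $r=1$. Write $h$ as a $d\times d$ array of blocks $h_{ab}$, and set $t=\sum_ah_{aa}$ and $w=h+I\otimes t$. Then $G(u)=(d+1)Y(u)-t$, where $Y(u)=\sum_{a,b}\bar u_au_bh_{ab}$. By \eqref{eq:design},
\[
\sum\nolimits_uM(u)\otimes Y(u)=\frac{w}{d+1},\qquad
\sum\nolimits_uM(u)\otimes Y(u)^*Y(u)=\frac{w^*w+I\otimes\tr_A(h^*h)+N}{(d+1)(d+2)},
\]
where $N$ has blocks $N_{pq}=\sum_bh_{qb}^*h_{pb}$. In the second formula, four of the six permutations make up $w^*w$. Expanding $G^*G$, we find
\[
\Gamma=\frac{d+1}{d+2}\bigl(I\otimes\tr_A(h^*h)+N\bigr)+h^*h-\frac{w^*w}{d+2}.
\]
We have $\tr_A(h^*h)\preceq d\norm h^2I$. For a vector $\xi$ with blocks $\xi_1,\dots,\xi_d\in\mathcal B$, the Cauchy--Schwarz inequality gives
\[
\langle\xi,N\xi\rangle=\sum\nolimits_{b,p,q}\langle h_{qb}\xi_p,h_{pb}\xi_q\rangle
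\le\sum\nolimits_{b,p}\sum\nolimits_q\norm{h_{qb}\xi_p}^2\le d\norm h^2\norm\xi^2.
\]
Hence $\Gamma\preceq(2d+1)\norm h^2I$.

For general $r$, let $\{\chi_u\}$ be an orthonormal family indexed by the outcomes at one site. Define a linear map on $d\times d$ matrices by
\[
\Lambda(Y)=\sum\nolimits_u\sqrt{d\,\nu(u)}\,\tr(X(u)Y)\,\chi_uu^*.
\]
Then $\Gamma=V^*V$ with $V=(\Lambda^{\otimes r}\otimes\mathrm{id})(h)$. By the case $r=1$, applying $\Lambda$ to one tensor factor multiplies the operator norm by at most $\sqrt{2d+1}$, whatever the other factors are. Apply it to the $r$ sites in turn.
\end{proof}

\subsection{Decoupling bound}
We now show that two groups of sites are nearly uncorrelated if measuring the first reveals little about the second.

\begin{prop}\label{prop:decouple}
For disjoint sets $A$, $B$, and $R$,
\[
\E\norm{\rho^R_{A\cup B}-\rho^R_A\otimes\rho^R_B}_1\le2(2d+1)^{|A|/2}\bigl(\eta_B(R)-\eta_B(R\cup A)\bigr)^{1/2}.
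\]
\end{prop}

\begin{proof}
Condition on the outcomes in $R$, and write $\omega=\rho^R_{A\cup B}$, $\alpha=\rho_B^{R\cup A}$, and $\beta=\rho_B^R$. Choose a Hermitian $h$ with $\norm h\le1$ that attains the trace norm of $\omega-\omega_A\otimes\beta$. Let $G$ and $\Gamma$ be as in Proposition \ref{prop:moment}; now $G$ is Hermitian. By \eqref{eq:cond},
\[
\norm{\omega-\omega_A\otimes\beta}_1=\E_R\tr G(\alpha-\beta).
\]
Since $\alpha-\beta=\sqrt\alpha(\sqrt\alpha-\sqrt\beta)+(\sqrt\alpha-\sqrt\beta)\sqrt\beta$, the Cauchy--Schwarz inequality and Proposition \ref{prop:pinsker} bound this quantity by
\[
\Bigl[(\E_R\tr\alpha G^2)^{1/2}+(\E_R\tr\beta G^2)^{1/2}\Bigr]\bigl(\E_RS(\alpha\|\beta)\bigr)^{1/2}.
\]
The two second moments equal $\tr\Gamma\omega$ and $\tr\Gamma(\omega_A\otimes\beta)$, so each is at most $(2d+1)^{|A|}$. Average over the outcomes in $R$, and use Jensen's inequality and \eqref{eq:drop}.
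\end{proof}

\section{Approximation of the free energy}
\label{sec:free}

The tensor product of the $X_i$ has mean $\rho$, but its factors are not positive. In this section we replace each factor by its conditional mean given the earlier outcomes, which is a state, and we estimate the error.

\subsection{Column-norm bound}

\begin{thm}\label{thm:free}
For every $k$-local Hamiltonian $H$ and every $T\ge0$,
\[
\gap_T(H)\le2(k-1)\sqrt{(2d+1)\log d}\;\colnorm{\mat K}.
\]
\end{thm}

\begin{proof}
Let $\rho$ attain $F_T(H)$. Put $\tau_i=\rho_i^{[i-1]}$ and $\tau=\tau_1\otimes\dots\otimes\tau_n$. Expand $S(\rho)$ by the chain rule and measure the conditioning sites in each term. This gives
\begin{equation}\label{eq:chain}
S(\rho)\le\sum\nolimits_i\eta_i([i-1])=\E S(\tau).
\end{equation}
Since $F_T^{\rm prod}(H)\le\E[\tr H\tau-TS(\tau)]$, it follows that
\begin{equation}\label{eq:energy}
\gap_T(H)\le\sum\nolimits_e\norm{h_e}\,\norm{\rho_e-\E\tau_e}_1.
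\end{equation}

We have $\rho_e=\E X_e$, and
\[
X_e-\tau_e=\sum\nolimits_{i\in e}\tau_{e_{<i}}\otimes(X_i-\tau_i)\otimes X_{e_{>i}}.
\]
Fix $i\in e$ and put $B=e_{>i}$. The outcomes in $[i-1]$ determine $\tau_{e_{<i}}$ and $\tau_i$. Given these outcomes, the $i$th term therefore has mean
\[
\tau_{e_{<i}}\otimes\bigl(\rho_{i\cup B}^{[i-1]}-\rho_i^{[i-1]}\otimes\rho_B^{[i-1]}\bigr),
\]
which vanishes when $B$ is empty. Set $w_{iB}=\eta_B([i-1])-\eta_B([i])$, so that $w_{i\emptyset}=0$. Proposition \ref{prop:decouple} yields
\[
\norm{\rho_e-\E\tau_e}_1\le2\sqrt{2d+1}\,\sum\nolimits_{i\in e}\sqrt{w_{i,e_{>i}}}.
\]

Insert this bound in \eqref{eq:energy}, and group the pairs $(e,i)$ according to the column $c=e\setminus i$:
\begin{equation}\label{eq:columns}
\gap_T(H)\le2\sqrt{2d+1}\,\sum\nolimits_c\sum\nolimits_{i\notin c}K_{ic}\sqrt{w_{i,c_{>i}}}.
\end{equation}
For a fixed nonempty $B$, the nonnegative numbers $w_{iB}$ with $i<\min B$ telescope, and their sum is at most $|B|\log d$. For a fixed $c$, the set $c_{>i}$ takes at most $k-1$ nonempty values, each of size at most $k-1$. Hence $\sum_{i\notin c}w_{i,c_{>i}}\le(k-1)^2\log d$. The theorem follows from the Cauchy--Schwarz inequality in each column of \eqref{eq:columns}.
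\end{proof}

\subsection{Optimality}
\label{sec:opt}
We first show that the column norm has the right order, already for qubits. Let $D\ge2$ be a power of two, and let $\mat W$ be a $D\times D$ Hadamard matrix. Put a qubit at each vertex of the complete bipartite graph with $D$ left vertices $i$ and $D$ right vertices $j$. In terms of the Pauli matrices, let
\begin{equation}\label{eq:example}
H=-\sqrt D\,\sum\nolimits_v\sigma^z_v-\sum\nolimits_{i,j}W_{ij}\,\sigma^x_i\sigma^x_j,
\end{equation}
where $v$ runs over all $2D$ vertices. Then $\colnorm{\mat K}=2D^{3/2}$.

In a product state, let $x_v$ and $z_v$ be the means of $\sigma_v^x$ and $\sigma_v^z$. Because $\norm{\mat W}=\sqrt D$ and $x_v^2+z_v^2\le1$, the energy is at least
\[
-\sqrt D\,\sum\nolimits_v\bigl(z_v+\tfrac12x_v^2\bigr)\ge-2D^{3/2}.
\]

Now start from the state $|0\cdots0\rangle$, in which every $\sigma^z_v$ equals one, and apply the unitary
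\[
U=\exp\Bigl(-\tfrac{\mathrm i\theta}2\sum\nolimits_{i,j}W_{ij}\,\sigma_i^x\sigma_j^y\Bigr).
\]
The terms in the exponent commute. With $L_j=\sum_iW_{ij}\sigma_i^x$, we have $U^*L_jU=L_j$ and
\[
U^*\sigma_j^xU=\sigma_j^x\cos(\theta L_j)+\sigma_j^z\sin(\theta L_j),\qquad
U^*\sigma_j^zU=\sigma_j^z\cos(\theta L_j)-\sigma_j^x\sin(\theta L_j).
\]
In the initial state, $L_j$ is distributed as a sum of $D$ independent signs. So in the final state $\sigma_j^z$ has mean $\cos^D\theta$, and $L_j\sigma_j^x$ has mean $D\sin\theta\cos^{D-1}\theta$. Exchanging the two sides shows that $\sigma_i^z$ also has mean $\cos^D\theta$. Take $\theta=\arcsin(1/(2\sqrt D))$. Then $\cos^D\theta\ge7/8$ by Bernoulli's inequality, and the energy is at most $-\frac78\cdot\frac52D^{3/2}$. Therefore
\begin{equation}\label{eq:lower}
\gap_0(H)\ge\tfrac3{16}D^{3/2}=\tfrac3{32}\colnorm{\mat K}.
\end{equation}
The gap per edge is at least $3/(16\sqrt D)$. Disjoint copies give examples with arbitrarily many sites. Since $\gap_T\ge\gap_0-Tn\log d$, large multiples of $H$ show that Theorem \ref{thm:free} has the right order at every temperature.

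Next we consider the dimension. Take $n=d$, and let $h_{ij}$ be the operator that swaps sites $i$ and $j$. Every swap has mean $-1$ in the antisymmetric state, and it has nonnegative mean in a product state. Hence
\[
\gap_0(H)\ge\binom d2=\tfrac12\sqrt{d-1}\,\colnorm{\mat K}.
\]
So the dependence on $d$ in Theorem \ref{thm:free} is optimal up to the factor $\sqrt{\log d}$. We do not know whether that factor is ever needed. For two-local ground energies it is not, and the example above is extremal.

\begin{prop}\label{prop:sharp}
If $k=2$, then $\gap_0(H)\le\frac12\sqrt{d-1}\,\colnorm{\mat K}$.
\end{prop}

\begin{proof}
Let $\psi$ be a ground vector. As in \cite{JWX26}, choose a product $\phi=\bigotimes_i\phi_i$ of unit vectors that maximizes $|\langle\phi,\psi\rangle|$. Rescale $\psi$ so that $\langle\phi,\psi\rangle=1$. For $v_i\perp\phi_i$ and $z\in\C$, maximality gives
\[
\Bigl|\Bigl\langle\bigotimes\nolimits_i(\phi_i+\bar zv_i),\psi\Bigr\rangle\Bigr|\le\prod\nolimits_i\bigl(1+|z|^2\norm{v_i}^2\bigr)^{1/2}.
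\]
The inner product is a polynomial in $z$ with constant term one. Letting $z\to0$ in all directions shows that its linear coefficient vanishes and that its quadratic coefficient has modulus at most $\frac12\sum_i\norm{v_i}^2$.

By the first fact, contracting $\psi$ with $\phi_l$ at all sites $l\ne i,j$ leaves $\phi_i\otimes\phi_j+b_{ij}$, where $b_{ij}\in\phi_i^\perp\otimes\phi_j^\perp$. In orthonormal bases of the spaces $\phi_i^\perp$, the $b_{ij}$ are the off-diagonal blocks of a complex symmetric matrix $\mat B$ with zero diagonal blocks. The second fact says that $|x^T\mat Bx|\le\norm x^2$ for all $x$, and polarization gives $\norm{\mat B}\le1$. Each site owns $d-1$ columns of $\mat B$, so $\sum_i\norm{b_{ij}}^2\le d-1$ for every $j$. Finally,
\[
F_0(H)=\langle\phi,H\psi\rangle=\langle\phi,H\phi\rangle+\sum\nolimits_{i<j}\langle\phi_i\otimes\phi_j,h_{ij}b_{ij}\rangle.
\]
Thus $\gap_0(H)\le\frac12\sum_j\sum_iK_{ij}\norm{b_{ij}}$, and the Cauchy--Schwarz inequality in each column finishes the proof.
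\end{proof}

\subsection{Example application}
Suppose that $H$ has $m$ terms, each of norm at most one and each acting on exactly $k$ sites. If the terms lie on the edges of a $D$-regular graph, then $\colnorm{\mat K}\le n\sqrt D=2m/\sqrt D$. We obtain the following improvement of the bound $12(d^2\log d/D)^{1/3}$ from \cite{BH16}.

\begin{cor}
On a $D$-regular graph,
\[
\frac{\gap_T(H)}m\le4\sqrt{\frac{(2d+1)\log d}D}\quad\text{for all }T\ge0,\qquad\text{and}\qquad\frac{\gap_0(H)}m\le\sqrt{\frac{d-1}D}.
\]
\end{cor}

For general $k$, the matrix $\mat K$ has at most $km$ nonzero entries, and they lie in at most $\binom n{k-1}$ columns. Hence $\colnorm{\mat K}^2\le km\binom n{k-1}$, and the gap per term is at most $C(n^{k-1}/m)^{1/2}$. The bound of \cite{Ber23} has the cube root of the same ratio.

\section{Approximation on sparse hypergraphs}
\label{sec:hyper}

When $k\ge3$ and no two terms share more than one site, each column of $\mat K$ that is indexed by two or more sites has at most one nonzero entry. Theorem \ref{thm:free} then gives no information. In this section we prove a bound that sees only pairs of sites. Each $X_j$ is now replaced by its conditional mean given a common random set of outcomes, with the outcome at $j$ left out.

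\begin{thm}\label{thm:hyper}
For every $k$-local Hamiltonian $H$, every $T\ge0$, and every $a\in(0,\frac14]$,
\[
\gap_T(H)\le6\,a^{1-k/2}(2d+1)^{(k-1)/2}\sqrt{\log d}\;\colnorm{\mat J}+aTn\log d.
\]
In particular, $\gap_0(H)\le3(8d+4)^{(k-1)/2}\sqrt{\log d}\,\colnorm{\mat J}$.
\end{thm}

\begin{proof}
Let $\rho$ attain $F_T(H)$. Independently of the measurement, draw $p$ uniformly from $[a,\frac12]$, and form a set $R$ by including each site independently with probability $p$. Put
\[
\tau_j=\rho_j^{R\setminus j}\qquad\text{and}\qquad\tau=\tau_1\otimes\dots\otimes\tau_n.
\]
Let $\bar\eta_j(p)$ be the mean of $\eta_j(R\setminus j)$ when the inclusion probability is $p$. This is a polynomial in $p$. It is nonincreasing on $[0,1]$ by \eqref{eq:drop}, and its values there lie in $[0,\log d]$.

Begin with the entropy. The inequality in \eqref{eq:chain} holds for every ordering of the sites. Order them by independent uniform labels in $[0,1]$ and average. The result is $S(\rho)\le\sum_j\int_0^1\bar\eta_j(p)\,dp$. The integral over $[0,a]$ is at most $a\log d$. By monotonicity, the integral over $[a,1]$ is at most the average of $\bar\eta_j$ over $[a,\frac12]$, which equals $\E S(\tau_j)$. Therefore
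\begin{equation}\label{eq:hyperstart}
\gap_T(H)\le\sum\nolimits_e\norm{h_e}\,\norm{\rho_e-\E\tau_e}_1+aTn\log d.
\end{equation}

Next, define the influence of site $i$ on a different site $j$ by
\[
w_{ij}=\E\bigl[\eta_j(R\setminus\{i,j\})-\eta_j((R\cup i)\setminus j)\bigr].
\]
The random variable in brackets is nonnegative. Differentiating the product measure of $R$ shows that, for fixed $p$, the means of these variables add up over $i$ to $-\bar\eta_j'(p)$. The range of $p$ has length at least $\frac14$, so
\begin{equation}\label{eq:budget}
\sum\nolimits_{i\ne j}w_{ij}\le4\log d.
\end{equation}

Fix a set $e$ of at most $k$ sites, and put $R_0=R\setminus e$. For $j\in e$, let
\[
\gamma_j=\E\bigl[\eta_j(R_0)-\eta_j(R_0\cup(e\setminus j))\bigr].
\]
We claim that
\begin{equation}\label{eq:joint}
\gamma_j\le a^{2-k}\sum\nolimits_{i\in e\setminus j}w_{ij}.
\end{equation}
List the elements of $e\setminus j$ as $i_1,i_2,\dots$, and put $A_r=\{i_1,\dots,i_r\}$. Then $\gamma_j$ is the sum over $r$ of the means of $\eta_j(R_0\cup A_{r-1})-\eta_j(R_0\cup A_r)$. On the event
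\[
R\cap(e\setminus\{i_r,j\})=A_{r-1},
\]
the $r$th difference equals the nonnegative variable that defines $w_{i_rj}$. Given $p$, this event is independent of $R_0$. Its probability is at least $a^{k-2}$, because $p$ and $1-p$ are both at least $a$. This proves \eqref{eq:joint}.

We compare $\rho_e$ with $\E\tau_e$ through the random state $\omega=\rho_e^{R_0}$, whose mean is $\rho_e$. Split off one site at a time, and recall that partial traces do not increase the trace norm. This gives
\[
\norm{\omega-\tau_e}_1\le\sum\nolimits_{j\in e}\norm{\omega-\omega_{e\setminus j}\otimes\omega_j}_1+\sum\nolimits_{j\in e}\norm{\omega_j-\tau_j}_1.
\]
By Proposition \ref{prop:decouple} and Jensen's inequality, the $j$th term of the first sum has mean at most $2(2d+1)^{(k-1)/2}\sqrt{\gamma_j}$. For the second sum, note that $R_0\subset R\setminus j\subset R_0\cup(e\setminus j)$. Hence $\E S(\tau_j\|\omega_j)\le\gamma_j$ by \eqref{eq:drop}, and Pinsker's inequality bounds the mean of the $j$th term by $\sqrt{2\gamma_j}$. Together with \eqref{eq:joint}, these estimates give
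\[
\norm{\rho_e-\E\tau_e}_1\le3\,a^{1-k/2}(2d+1)^{(k-1)/2}\sum\nolimits_{j\in e}\sum\nolimits_{i\in e\setminus j}\sqrt{w_{ij}}.
\]
Multiply by $\norm{h_e}$ and sum over $e$. The double sum becomes $\sum_j\sum_iJ_{ij}\sqrt{w_{ij}}$. By \eqref{eq:budget} and the Cauchy--Schwarz inequality in each column, this is at most $2\sqrt{\log d}\,\colnorm{\mat J}$. Substituting in \eqref{eq:hyperstart} proves the first assertion. The second is the case $T=0$, $a=\frac14$.
\end{proof}

Call $H$ \emph{$(D,\Delta)$-regular} if each of its $m$ terms acts on exactly $k$ sites and has norm at most one, each site meets exactly $D$ terms, and each pair of sites shares at most $\Delta$ terms. Then $n=km/D$. The entries of $\mat J$ are at most $\Delta$ and its column sums are at most $(k-1)D$, so $\colnorm{\mat J}\le n\sqrt{(k-1)D\Delta}$.

\begin{cor}\label{cor:hyper}
If $H$ is $(D,\Delta)$-regular, then
\[
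\frac{\gap_0(H)}m\le C\sqrt{\frac\Delta D}\qquad\text{and}\qquad\frac{\gap_T(H/D)}n\le C(1+T)\Bigl(\frac\Delta D\Bigr)^{1/k}.
\]
\end{cor}

For the second bound, we may assume that $\Delta\le D$ and take $a=\frac14(\Delta/D)^{1/k}$.

\subsection{Optimality}
The first bound in Corollary \ref{cor:hyper} has the right order for every $k$. Let $D\ge k$ be a power of two. Distribute the one-site terms of \eqref{eq:example} over the edges, then shift and rescale, to get
\[
h_{ij}=-\tfrac16\bigl(3I+W_{ij}\sigma_i^x\sigma_j^x+D^{-1/2}(\sigma_i^z+\sigma_j^z)\bigr),\qquad-I\preceq h_{ij}\preceq0.
\]
Label each side of the graph by the field $\mathbb F_D$, and add $k-2$ more groups of qubits labeled the same way. Choose distinct nonzero elements $\alpha_3,\dots,\alpha_k$ of the field. Extend the edge $(i,j)$ by the qubit $i+\alpha_lj$ of each new group $l$, and tensor $h_{ij}$ with the projector $|0\rangle\langle0|$ on each added qubit.

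Any two sites of a term determine $(i,j)$, so the new Hamiltonian is $(D,1)$-regular. Since $h_{ij}\preceq0$, resetting the added qubits to $|0\rangle$ never raises the energy. The gap is therefore that of $\sum h_{ij}$. By \eqref{eq:lower}, it is at least $1/(32\sqrt D)$ per term.

We do not know the optimal rate at positive temperature when $k\ge3$.

\subsection{Example application}
Suppose that each site meets $D$ terms and that each pair of sites together meets at least $2(1-\epsilon)D$. This is the local expansion hypothesis of \cite{AE15}, imposed only on pairs. It says that we may take $\Delta=2\epsilon D$.

By Corollary \ref{cor:hyper}, some product state then has energy at most $F_0(H)+C\sqrt\epsilon\,m$. A product state can be written down to polynomial precision, and its energy can be evaluated in polynomial time. Consequently, for fixed $k$ and $d$, distinguishing $F_0(H)\le E$ from $F_0(H)\ge E+2C\sqrt\epsilon\,m$ is in {\sf NP}, with no commutativity assumption. Unless ${\sf QMA}={\sf NP}$, a quantum PCP theorem with promise gap $\delta$ per term cannot be proved with $(D,\Delta)$-regular instances in which $\Delta/D$ is a sufficiently small multiple of $\delta^2$.

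\section{Sampling error bound}
\label{sec:sampling}

Let $H=\sum_{|e|=k}h_e$ with $\norm{h_e}\le1$. A tuple $v=(v_1,\dots,v_q)\in[n]^q$ defines a Hamiltonian $H_v$ on $q$ sites, in which site $a$ plays the role of site $v_a$. A set of $k$ sites carries the corresponding term of $H$ if its labels are distinct, and it carries no term otherwise. The free energy densities of the system and of the sample are
\[
\varphi=n^{-1}F_T(n^{1-k}H)\qquad\text{and}\qquad\varphi(v)=q^{-1}F_T(q^{1-k}H_v).
\]

\begin{thm}\label{thm:sampling}
Let $k\le q\le n$, and let $v$ be uniform on $[n]^q$. Then, for all $T\ge0$ and $t>0$,
\[
\mathbb P\bigl(|\varphi(v)-\varphi|>Cq^{-1/2}+t\bigr)\le2\mathrm e^{-qt^2/2}.
\]
\end{thm}

\begin{proof}
Changing one label changes $q^{1-k}H_v$ by at most $2$ in operator norm, so it changes $\varphi(v)$ by at most $2/q$. By McDiarmid's bounded differences inequality, it is enough to prove that $|\E\varphi(v)-\varphi|\le C/\sqrt q$.

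Define $\psi$ and $\psi(v)$ in the same way as $\varphi$ and $\varphi(v)$, with $F_T^{\rm prod}$ in place of $F_T$. The matrix $\mat K$ of $q^{1-k}H_v$ has column norm at most $\sqrt q$. Theorem \ref{thm:free} therefore gives $|\varphi(v)-\psi(v)|\le C/\sqrt q$, and likewise $|\varphi-\psi|\le C/\sqrt n$. Let $\psi_q=\E\psi(v)$, where we now allow any $q\ge k$. It remains to show that $|\psi_q-\psi|\le C/\sqrt q$.

For a tuple $y$ of Hermitian one-site matrices, put $P(y)=\sum_e\tr(h_ey_e)$, and define $P_v$ in the same way from $H_v$. Then
\[
\psi(v)=\min_{f}\Bigl[q^{-k}P_v(f)-Tq^{-1}\sum\nolimits_aS(f_a)\Bigr],
\]
where $f$ ranges over tuples of states. Let $\sigma$ be an optimal tuple for $\psi$, and take $f_a=\sigma_{v_a}$. The mean of the entropy term is unchanged, and the mean of the energy term is multiplied by $q(q-1)\cdots(q-k+1)/q^k$. Hence $\psi_q\le\psi+k^2/q$.

Sites with the same label enter $P_v$ only through the sum of their matrices. By concavity of $S$, we may give them equal states. Thus $\psi(v)$ is the value of
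\[
\mu\longmapsto\min_\sigma\Bigl[P(\mu_1\sigma_1,\dots,\mu_n\sigma_n)-T\sum\nolimits_i\mu_iS(\sigma_i)\Bigr]
\]
at the empirical distribution of $v$. This function is continuous, and it equals $\psi$ at the uniform distribution. So $\psi_q\to\psi$ as $q\to\infty$. We will show that
\begin{equation}\label{eq:halving}
\psi_{2q}\le\psi_q+C/\sqrt q.
\end{equation}
Summing \eqref{eq:halving} over $q,2q,4q,\dots$ then gives $\psi\le\psi_q+C/\sqrt q$, as required.

To prove \eqref{eq:halving}, we symmetrize. Put $N=2q$ and fix $v\in[n]^N$. Let $\varepsilon_1,\dots,\varepsilon_q$ be independent Rademacher variables, and set $\delta_a=1+\varepsilon_a$ and $\delta_{q+a}=1-\varepsilon_a$. Let $v'$ be the subtuple on which $\delta=2$. If $v$ is uniform, then $v'$ is uniform on $[n]^q$. Take an optimal tuple $x$ for $\psi(v')$, and extend it to all $N$ sites by arbitrary states. Writing $\delta x=(\delta_ax_a)_a$, we have by homogeneity
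\[
N\psi(v')=N^{1-k}P_v(\delta x)-T\sum\nolimits_a\delta_aS(x_a).
\]

Let $\mathcal G$ be the convex hull of the gradients $N^{1-k}\nabla P_v(y)$ with $\max_a\norm{y_a}_1\le2$. This set is compact, and it does not depend on the signs. For each tuple $f$ of states, the mean value theorem provides $g\in\mathcal G$ such that
\[
N^{1-k}\bigl(P_v(f)-P_v(\delta x)\bigr)=\sum\nolimits_a\tr g_a(f_a-\delta_ax_a).
\]
It follows that
\[
N\bigl(\psi(v)-\psi(v')\bigr)\le\min_f\max_{g\in\mathcal G}\sum\nolimits_a\Bigl[\tr g_af_a-TS(f_a)-\delta_a\bigl(\tr g_ax_a-TS(x_a)\bigr)\Bigr].
\]
The sum is continuous, convex in $f$, and affine in $g$. By the minimax theorem, we may minimize over $f$ first. Since $\delta_a\ge0$ and $\tr g_ax_a-TS(x_a)\ge F_T(g_a)$, we obtain
\[
N\bigl(\psi(v)-\psi(v')\bigr)\le\max_{g\in\mathcal G}\sum\nolimits_a(1-\delta_a)F_T(g_a).
\]

Split this maximum into one over the first $q$ sites and one over the last $q$. On either half $Q$, the coefficients $1-\delta_a$ are independent Rademacher variables. The function $F_T$ is $1$-Lipschitz for the operator norm, and hence for the Frobenius norm. Proposition \ref{prop:maurer} bounds the mean of each half by
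\[
\sqrt2\,\E\max_{g\in\mathcal G}\sum\nolimits_{a\in Q}\tr(Z_ag_a),
\]
where the $Z_a$ are independent Hermitian matrices with Rademacher coordinates in an orthonormal basis.

The last maximum is attained at one of the gradients that generate $\mathcal G$. Write $h^v_e$ for the terms of $H_v$, and group the gradient by the set $c$ of $k-1$ undifferentiated sites. Since $\norm{y_c}_1\le2^{k-1}$,
\[
\max_{g\in\mathcal G}\sum\nolimits_{a\in Q}\tr(Z_ag_a)\le(2/N)^{k-1}\sum\nolimits_{|c|=k-1}\frobnorm{\sum\nolimits_{a\in Q\setminus c}\tr_a\bigl[(Z_a\otimes I)h^v_{c\cup a}\bigr]}.
\]
In each column $c$, the summands are independent, centered, and of Frobenius norm at most $C$. Their cross terms have mean zero, so the column has mean norm at most $C\sqrt N$. There are at most $N^{k-1}$ columns. Thus the mean of $N(\psi(v)-\psi(v'))$ over the signs is at most $C\sqrt N$. Averaging over $v$ gives \eqref{eq:halving}.
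\end{proof}

\subsection{Comparison with previous results}
Theorem \ref{thm:sampling} shows that $C\epsilon^{-2}$ sites determine the free energy density within $\epsilon$, with probability $0.99$. We sample with replacement, which is immaterial when $n\gg q^2$.

The rate cannot be improved. Take $h_e=k^{-1}\sum_{i\in e}b_iI$, where half of the $b_i$ equal $1$ and half equal $-1$, and let $n\gg q^2$. When the sampled labels are distinct, $\varphi(v)-\varphi$ is $\binom qkq^{-k}$ times the sample mean of the $b_i$. It therefore has order $q^{-1/2}$.

For classical Ising models with couplings of size $O(1/n)$, Jain, Koehler, and Mossel \cite{JKM18} use $O(\epsilon^{-8}\log(1/\epsilon))$ sites, and they show that some power of $1/\epsilon$ is necessary. For the ground energy of dense two-local quantum Hamiltonians, Bergamaschi \cite{Ber23} uses $\tilde O(\epsilon^{-6})$ sites. Theorem \ref{thm:sampling} shows that the correct exponent is $2$ in both problems.

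\end{document}
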